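\documentclass[final,a4paper]{elsarticle}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3.2cm,bottom=4cm]{geometry}

\newtheorem{thmy}{Theorem}
\renewcommand{\thethmy}{\Alph{thmy}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sig}{\Sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\BS}[2]{\mathbf{BS}_{#1,#2}}
\newcommand{\BG}{\mathbf{G}_{1,2}}
\newcommand{\topic}[1]{\medskip\noindent{\bf #1.}}

\begin{document}
\begin{frontmatter}

\title{The growth rate of elliptic elements and strongly generic sets in amalgamated products and HNN extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

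\begin{abstract}
Diekert, Myasnikov and Wei{\ss} proved that, in a non-degenerate amalgamated product or HNN extension, exponentially few words represent elliptic elements. For acylindrical splittings, a theorem of Ding and Yang gives the same conclusion when group elements are counted in the balls of any Cayley graph. We determine the exponent.

Let $\om$ be the growth rate of the group, $\om_V$ that of the vertex groups, and $\om_\infty$ that of the stabilizers of long segments of the Bass--Serre tree, all in the same word metric. For every non-degenerate splitting, the growth rate of the elliptic elements lies between $\max\{\om_V,\om/2\}$ and $\max\{\om_V,\om/2+\om_\infty\}$. It equals the lower bound if the splitting is acylindrical or the group is word-hyperbolic. The upper bound is optimal, and there are amalgams in which the vertex groups are exponentially negligible while the elliptic elements have positive density. If the vertex groups are abelian, hyperbolic elements are strongly generic in every Cayley graph.

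In order to obtain estimates up to constant factors, we also show that every finitely generated acylindrically hyperbolic group has purely exponential growth for every finite generating set. This answers a question of Choi and, together with work of Ding and Yang, proves the conjecture of Antol\'in and Ciobanu on conjugacy growth series.
\end{abstract}

\begin{keyword}
generic case complexity \sep growth rate \sep amalgamated product \sep HNN extension \sep conjugacy problem \sep acylindrically hyperbolic group
\MSC 20F65 \sep 20E06 \sep 20F69
\end{keyword}
\end{frontmatter}

\section{Introduction}\label{sec:intro}

Conjugacy in an amalgamated product or HNN extension is often easy to decide for \emph{hyperbolic} elements, that is, for elements which have no conjugate in a vertex group. The remaining elements are called \emph{elliptic}, and their number measures how often such an algorithm fails. Following \cite{KMSS}, a set of inputs is strongly generic if the proportion of inputs outside it decays exponentially. The main theorem of Diekert, Myasnikov and Wei{\ss} \cite{DMW} says that, apart from two degenerate cases, hyperbolic elements are strongly generic among all words and among all cyclically reduced words. For random words this has been extended to general non-elementary actions on hyperbolic spaces, see \cite{MT,BMSS}.

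A random word favors those elements which have many representatives. If every element of a ball in the Cayley graph is counted once, the problem becomes more general: reduced words are the special case of a free group. It also becomes harder. The proof in \cite{DMW} moves an elliptic word into a vertex group by a cyclic permutation. This operation is at most $n$-to-one on words of length $n$, but it may identify exponentially many group elements. In fact, the statement for elements fails in $F_2\times F_3$ (Example~\ref{ex:product}).

Positive results were obtained for word-hyperbolic groups by Gekhtman, Taylor and Tiozzo \cite{GTT} and for strongly contracting elements by Yang \cite{Yang20}. Choi \cite{Choi} proved genericity in every Cayley graph of an acylindrically hyperbolic group. The strongest result known to us is due to Ding and Yang \cite{DY}, who established strong genericity for every finite generating set whenever the action has two independent strongly contracting WPD elements. In a different direction, Valiunas \cite{Val} treated ascending HNN extensions of $\Z^m$. These theorems show that there is an exponential gap. Here we ask how large the gap is, and what happens without WPD elements.

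\topic{Outline} Theorem~\ref{thm:main} bounds the growth rate of the elliptic elements from both sides, under exactly the hypotheses of \cite{DMW} and for every finite symmetric generating set. For acylindrical splittings and for word-hyperbolic groups the rate is determined: it is the larger of the growth rate of the vertex groups and half the growth rate of the group.

One would like to have this formula for all splittings or, at least, to know that hyperbolic elements are strongly generic as soon as the vertex groups are strongly negligible. The latter is the principle behind \cite{DMW}. Theorem~\ref{thm:sharp} refutes both statements and shows that the upper bound of Theorem~\ref{thm:main} is optimal. Theorem~\ref{thm:abelian} gives strong genericity for all splittings with abelian vertex groups; this includes the non-solvable Baumslag--Solitar groups, which have no WPD elements. Theorem~\ref{thm:pure} establishes purely exponential growth for all finitely generated acylindrically hyperbolic groups. It allows us to pass from exponents to estimates up to constant factors.

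Several ideas have predecessors. The exponent $1/2$ is familiar from counting in a single conjugacy class \cite{PP}, and shortening by conjugation is used in \cite{Yang20,DY}. The insertion argument for Theorem~\ref{thm:abelian} comes from the study of growth tightness \cite{Sam,DY}. The examples for Theorem~\ref{thm:sharp} use inverted orbits as in Bartholdi and Erschler \cite{BE}. The central step for Theorem~\ref{thm:pure} is close in spirit to the count of forbidden words by Fujiwara and Sela \cite{FS} and to the supporting hyperplane lemmas of percolation theory \cite{Hut,CS}.

Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:results} contains the statements and their applications. Theorem~\ref{thm:pure} is proved in Section~\ref{sec:pure}, the other theorems in Section~\ref{sec:proofs}.

\section{Notation}\label{sec:notation}

\noindent{\bf Groups.} All groups $G$ come with a finite generating set $\Sig=\Sig^{-1}$, and $|g|$ denotes word length. A \emph{splitting} of $G$ is a decomposition $G=H\star_AK$ or $G=\langle H,t\mid tat^{-1}=\varphi(a),\ a\in A\rangle$. We call it \emph{non-degenerate} if $[H:A]\geq3$ and $[K:A]\geq2$ in the first case, and if $A\neq H\neq\varphi(A)$ in the second. Then $G$ contains a non-abelian free subgroup. Neither the vertex groups $H,K$ nor the edge group $A$ need to be finitely generated. The set of elliptic elements is denoted by $E$.

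\topic{Growth} For $X\subseteq G$ and $r\geq0$ put
\[
X(r)=\{g\in X\mid |g|\leq r\},\qquad \om(X)=\limsup_{n\to\infty}\frac1n\log\#X(n),
\]
with $\om(\emptyset)=0$. Thus, subgroups are always measured in the metric of $G$. We have $\om(gXh)=\om(X)$ and $\om(X\cup X')=\max\{\om(X),\om(X')\}$. Write $\om=\om(G)$. By submultiplicativity, this is a limit, and $\#G(n)\geq e^{\om n}$ for all $n$.

\topic{Strongly generic sets} A set $X\subseteq G$ is \emph{strongly negligible} if $\#X(n)/\#G(n)\in2^{-\Omega(n)}$ or, equivalently, if $\om(X)<\om$. In this case its complement is \emph{strongly generic}. Counting in spheres instead of balls leads to the same notion.

\topic{Trees} Let $T$ be the Bass--Serre tree of the splitting \cite{Serre}, with a base vertex $o$. The action has no inversions, and $E$ is the union of the vertex stabilizers. If $g\in E$, then the segment $[o,go]$ has even length, $g$ fixes its midpoint, and $g$ maps its first half onto its second half, reversed. For a segment $\pi$ let $G_\pi$ be the pointwise stabilizer. Define
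\[
\om_k=\sup\{\om(G_\pi)\mid \pi\text{ is a segment of length }k\},\qquad
\om_V=\om_0,\qquad \om_\infty=\lim_{k\to\infty}\om_k .
\]
The sequence $\om_k$ is non-increasing. Moreover, $\om_V$ is the largest growth rate of a vertex group, and $\om_\infty\leq\om(A)$.

\topic{Acylindricity} An isometric action is \emph{acylindrical} if for each $\rho$ there are $\Lambda,M$ such that, for any two points at distance at least $\Lambda$, at most $M$ elements move both by at most $\rho$. A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a geodesic hyperbolic space \cite{Osin}. A splitting is \emph{acylindrical} if, for some $k$, the stabilizers of segments of length $k$ have bounded finite order. Then $\om_\infty=0$. The action on $T$ is acylindrical, too, because an element which moves both ends of a long segment by at most $\rho$ shifts the middle part along the segment by at most $\rho$. If the splitting is also non-degenerate, $G$ is therefore acylindrically hyperbolic.

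\topic{Rapid decay} The group $G$ has \emph{rapid decay} if there is a polynomial $P$ such that $\norm{\xi*\psi}_2\leq P(r)\norm{\xi}_2\norm{\psi}_2$ for all finitely supported functions $\xi,\psi$ on $G$ with $\xi$ supported in $G(r)$.

\section{Results}\label{sec:results}

\begin{thmy}\label{thm:main}
For every non-degenerate splitting of $G$ and every finite symmetric generating set,
\[
\max\Big\{\om_V,\ \frac\om2\Big\}\ \leq\ \om(E)\ \leq\ \max\Big\{\om_V,\ \frac\om2+\om_\infty\Big\}.
\]
Moreover, the following holds:
\begin{enumerate}
\item\label{it:exact} If $\om_\infty=0$ (in particular, if the splitting is acylindrical) or if $G$ is word-hyperbolic, then $\om(E)=\max\{\om_V,\om/2\}$.
\item\label{it:order} If the splitting is acylindrical and $\om_V<\om/2$, then $\#E(n)/\#G(n)\in\Theta(e^{-\om n/2})$.
\item\label{it:rd} If $G$ has rapid decay, then $\om(E)\leq\max\{\om_V,(\om+\om_\infty)/2\}$.
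\end{enumerate}
\end{thmy}

The term $\om_\infty$ in the upper bound cannot be reduced:

\begin{thmy}\label{thm:sharp}
\begin{enumerate}
\item\label{it:ratio} For each $\theta\in[0,1/2]$ there is a sequence of non-degenerate amalgams, with generating sets, along which $\om_V/\om\to\theta$, $\om_\infty/\om\to\theta$ and $\om(E)/\om\to1/2+\theta$.
\item\label{it:dense} For each $\eps>0$ there is a non-degenerate amalgam, with a generating set, such that $\om_V\leq(1/2+\eps)\om$ and $\inf_n\#E(n)/\#G(n)>0$.
\end{enumerate}
\end{thmy}

\begin{thmy}\label{thm:abelian}
Let $G$ have a non-degenerate splitting with abelian vertex groups. Then the hyperbolic elements are strongly generic for every finite symmetric generating set. In the case of an amalgam we have $\om(E)=\om/2$.
\end{thmy}

Part~\ref{it:order} of Theorem~\ref{thm:main} depends on the next result, which is not restricted to trees.

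\begin{thmy}\label{thm:pure}
Let $G$ be an acylindrically hyperbolic group with a finite symmetric generating set. Then there is a constant $C$ such that $e^{\om n}\leq\#G(n)\leq Ce^{\om n}$ for all $n$.
\end{thmy}

This was known when the Cayley graph has a strongly contracting element \cite{Yang19}. Choi \cite[Section~1.4]{Choi} asked for it in mapping class groups and in $\mathrm{Out}(F_N)$, and the general case is listed as open in \cite[Section~1.2]{DY}. Upper bounds with an additional subexponential factor, polynomial for mapping class groups, are given in \cite{DYtrack}.

\begin{example}\label{ex:product}
Write $F_2\times F_3=(\Z\times F_3)\star_{F_3}(\Z\times F_3)$ and take the standard generators. Then $\om_V=\om=\log5$, so the hyperbolic elements are not strongly generic. This example is from \cite{GTT}. In Theorem~\ref{thm:sharp}\,(\ref{it:dense}) the failure has a different cause, as the vertex groups are small there. $\Diamond$
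\end{example}

\begin{example}\label{ex:baumslag}
Let $\BS12=\langle a,t\mid tat^{-1}=a^2\rangle$, and consider the Baumslag group $\BG=\langle\BS12,b\mid bab^{-1}=t\rangle$. In $\BS12$ the subgroup $\langle t\rangle$ is malnormal and meets all conjugates of $\langle a\rangle$ trivially. Every edge of $T$ has an end at which its stabilizer is of type $\langle t\rangle$. Looking at the middle edge, we see that segments of length three have trivial stabilizers. Hence, $\om(E)=\max\{\om(\BS12),\om/2\}$ for every generating set of $\BG$. $\Diamond$
\end{example}

\begin{example}
The groups $\BS pq=\langle a,t\mid ta^pt^{-1}=a^q\rangle$ with $2\leq p\leq q$ commensurate $\langle a\rangle$. They are therefore not acylindrically hyperbolic \cite{Osin}, and \cite{Choi,DY} do not apply. Theorem~\ref{thm:abelian} does. The case $p=1<q$ is covered by \cite{Val}. $\Diamond$
\end{example}

Before turning to the proofs, we draw some consequences. The first two are immediate from the theorems or nearly so.

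\begin{corollary}\label{cor:iff}
Consider a non-degenerate splitting such that $\om_\infty<\om/2$ or $G$ has rapid decay. Then the hyperbolic elements are strongly generic if and only if the vertex groups are strongly negligible.
\end{corollary}

By Theorem~\ref{thm:sharp}\,(\ref{it:dense}), the constant $1/2$ cannot be increased. We do not know what happens for $\om_\infty=\om/2$.

\begin{corollary}\label{cor:words}
Consider a non-degenerate splitting of $G$ and a generating alphabet of $d$ letters which is closed under formal inverses. Let $\alpha$ be the growth rate of the set of reduced words which represent elements of the vertex groups. Then the reduced words representing elliptic elements have growth rate exactly $\max\{\alpha,\frac12\log(d-1)\}$.
\end{corollary}

\begin{proof}
The free group of reduced words acts on $T$ through $G$. This gives a splitting of the free group with the same indices, to which Theorem~\ref{thm:main}\,(\ref{it:exact}) applies.
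\end{proof}

The non-amenability of the Schreier graphs, proved in \cite{DMW}, means that $\alpha<\log(d-1)$. As a positive proportion of reduced words is cyclically reduced, we recover the strong genericity among cyclically reduced words.

The last two corollaries use the following results of Ding and Yang \cite[Sections~1.1 and~1.2]{DY}, valid for all finite symmetric generating sets.
\begin{enumerate}
\item[(a)] If $G$ acts on a geodesic space with two independent strongly contracting WPD elements, then such elements are strongly generic. In particular, $\om_V\leq\om(E)<\om$ for non-degenerate acylindrical splittings.
\item[(b)] If $G$ is acylindrically hyperbolic, the number $c_n$ of conjugacy classes which meet $G(n)$ is in $\Theta(\#G(n)/n)$. If, in addition, $\#G(n)\in\Theta(e^{\om n})$, then $\sum_nc_nz^n$ is transcendental over $\mathbb Q(z)$.
\end{enumerate}

\begin{corollary}
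Let $G$ have a non-degenerate splitting of one of the following kinds:
\begin{enumerate}
\item the vertex groups are finitely generated free abelian;
\item the edge group is finite, and the word problem of $G$ is decidable in polynomial time;
\item $G=\BG$, split as in Example~\ref{ex:baumslag}.
\end{enumerate}
Then conjugacy is decidable in polynomial time for all words that represent elements of a strongly generic subset of $G$. In the last two cases the exceptional elements make up a fraction of at most $e^{-\gamma n+o(n)}$ of $G(n)$, where $\gamma=\min\{\om/2,\om-\om_V\}>0$.
\end{corollary}

\begin{proof}
Polynomial time algorithms for hyperbolic inputs are given in \cite[Section~3]{DMW} for the first two cases and in \cite{DMW14} for the third. In the first case use Theorem~\ref{thm:abelian}. The other splittings are acylindrical, so Theorem~\ref{thm:main} and (a) apply.
\end{proof}

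Theorem~\ref{thm:pure} and (b) together prove the conjecture of Antol\'in and Ciobanu \cite{AC}:

\begin{corollary}
For every finite symmetric generating set of an acylindrically hyperbolic group we have $c_n\in\Theta(e^{\om n}/n)$, and the conjugacy growth series is transcendental.
\end{corollary}

\section{Balls and acylindrical actions}\label{sec:pure}

In this section we prove Theorem~\ref{thm:pure} by showing that $\#G(n)$ is almost supermultiplicative. The guiding fact is that a finite tree has more leaves than branch points. Accordingly, a positive proportion of the ball can be continued in a direction in which the ball has no further elements.

\topic{Gromov products} Fix a non-elementary acylindrical action of $G$ on a hyperbolic space $X$, and a point $o\in X$. Write $d(g,h)=d_X(go,ho)$, $\norm g=d(1,g)$ and $(g,h)_p=\frac12(d(p,g)+d(p,h)-d(g,h))$. For some $\delta>0$ and all $g,h,z,p\in G$ we have
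\begin{gather}
(g,h)_p\geq\min\{(g,z)_p,(z,h)_p\}-\delta,\label{eq:hyp}\\
(1,z)_g+(g,z)_1=\norm g,\qquad \norm z=\norm g+d(g,z)-2(1,z)_g.\label{eq:id}
\end{gather}
The following lemma compares two points which are both close to the way from $1$ to $z$.

\begin{lemma}\label{lem:order}
Let $(1,z)_g\leq\lambda$, $(1,z)_h\leq\lambda$ and $\norm g\leq\norm h$. Then
\[
d(g,h)\leq\norm h-\norm g+2\lambda+2\delta\qquad\text{and}\qquad (h,z)_g\geq d(g,h)-2\lambda-\delta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hyp} and \eqref{eq:id} we have $(g,h)_1\geq\norm g-\lambda-\delta$, which is the first inequality. Since $d(g,z)\geq\norm z-\norm g$ and $d(h,z)\leq\norm z-\norm h+2\lambda$, we get $2(h,z)_g\geq d(g,h)+\norm h-\norm g-2\lambda$. Now insert the first inequality.
\end{proof}

\topic{Constants} By \cite[Theorem~1.1]{Osin}, $G$ contains infinitely many pairwise independent loxodromic elements. Taking large powers of four of them, we find $\kappa\geq\delta$ with the following property: for every $\Lambda$ there is a four-element set $F\subseteq G$ such that $\norm x\geq\Lambda$ for all $x\in F$ and
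\[
(x,x')_1\leq\kappa-\delta,\qquad (x^{-1},x'^{-1})_1\leq\kappa-\delta\qquad\text{for distinct }x,x'\in F.
\]
By \eqref{eq:hyp}, for each $g$ there is at most one $x\in F$ with $(g,x)_1>\kappa$, and at most one with $(g,x^{-1})_1>\kappa$. Put $R=3\kappa+9\delta$ and $\rho=3R+4\kappa+2\delta$. Choose $\Lambda>2\kappa+3\delta$ and $M$ as in the definition of acylindricity for $\rho$. Fix a corresponding set $F$, and let $c=\max_{x\in F}|x|$.

\begin{lemma}\label{lem:separated}
For every $n$ there is $P\subseteq G(n+c)$ with $\#P\geq\#G(n)/(4M)$ such that $d(g,h)>R$ for distinct $g,h\in P$.
\end{lemma}

\begin{proof}
There is $f\in F$ such that at least a quarter of all $g\in G(n)$ satisfy $(1,gf)_g=(g^{-1},f)_1\leq\kappa$. Let $g,h$ be two of them with $d(gf,hf)\leq R$. Then $(1,gf)_h\leq\kappa+R$, and $\norm g$ and $\norm h$ differ by at most $R+2\kappa$ by \eqref{eq:id}. Lemma~\ref{lem:order} yields $d(g,h)\leq\rho$. So $g^{-1}h$ moves both $o$ and $fo$ by at most $\rho$. For given $g$ this leaves at most $M$ choices for $h$. Thus, $P$ can be selected greedily from the elements $gf$.
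\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
Let $m,n\geq0$, and let $P$ be as in Lemma~\ref{lem:separated}. There are $x_0\in F$ and $B\subseteq G(m)$ with $\#B\geq\#G(m)/4$ such that $(x^{-1},b)_1\leq\kappa$ for all $b\in B$ and $x\in F\setminus\{x_0\}$. A pair $(g,x)\in P\times(F\setminus\{x_0\})$ is \emph{admissible} if $(1,gx)_g\leq\kappa$. There are at least $2\#P$ admissible pairs. For these we define
\[
O_j(g,x)=\{z\in G\mid (gx,z)_g>\kappa+j\delta\}\qquad(j=1,2,3).
\]
By \eqref{eq:hyp}, each $z\in O_1(g,x)$ satisfies $(1,z)_g\leq\kappa+\delta$, and $O_1(g,x)\cap O_1(g,x')=\emptyset$ for $x\neq x'$. Lemma~\ref{lem:order}, the choice of $R$ and \eqref{eq:hyp} give, for $j\in\{2,3\}$ and $h\in P\setminus\{g\}$:
\begin{equation}\label{eq:shadow}
z\in O_j(g,x),\quad (1,z)_h\leq\kappa+2\delta,\quad\norm h\geq\norm g\quad\Longrightarrow\quad h\in O_{j-1}(g,x).
\end{equation}
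Indeed, $(h,z)_g\geq R-2\kappa-5\delta>\kappa+3\delta$. Call an admissible pair \emph{free} if $O_2(g,x)\cap P=\emptyset$.

We claim that at most $\#P$ admissible pairs are not free. For each such pair $(g,x)$ fix $z\in O_2(g,x)\cap P$. Its \emph{candidates} are the $h\in P\setminus\{g\}$ with $\norm h\geq\norm g$ and $(1,z)_h\leq\kappa+2\delta$. By \eqref{eq:id}, $z$ is a candidate. Assign to $(g,x)$ a candidate $h$ for which $\norm h$ is least. Then $h\in O_1(g,x)$ by \eqref{eq:shadow}.

Suppose that the same $h$ is assigned to a different pair $(g',x')$. Then $g\neq g'$, and by symmetry we may assume $\norm{g'}\geq\norm g$. We have $(1,h)_{g'}\leq\kappa+\delta$, hence $\norm h\geq\norm{g'}+\delta$ by \eqref{eq:id}. Therefore,
\[
(g',z)_1\geq\min\{\norm{g'}-\kappa-\delta,\ \norm h-\kappa-2\delta\}-\delta=\norm{g'}-\kappa-2\delta .
\]
So $g'$ is a candidate for $(g,x)$ with $\norm{g'}<\norm h$, a contradiction. The assignment is injective, and the claim follows. In particular, there are at least $\#P$ free pairs.

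For distinct free pairs the sets $O_3(g,x)$ and $O_3(g',x')$ are disjoint. This is clear for $g=g'$. Otherwise let $\norm{g'}\geq\norm g$; a common element would give $g'\in O_2(g,x)$ by \eqref{eq:shadow}. Finally, $gxB\subseteq O_3(g,x)$, because $(gx,gxb)_g=\norm x-(x^{-1},b)_1\geq\Lambda-\kappa$ for $b\in B$. Hence, the products $gxb$ with $(g,x)$ free and $b\in B$ are all distinct, and
\[
\#G(n+m+2c)\geq\frac{\#G(n)\cdot\#G(m)}{16M}.
\]
By induction, $\#G(j(n+2c))\geq(\#G(n)/16M)^j$. Taking $j$-th roots and letting $j\to\infty$ gives $\#G(n)\leq16M\,e^{\om(n+2c)}$.
\end{proof}

\section{Proofs for Theorems \ref{thm:main}, \ref{thm:sharp}, and \ref{thm:abelian}}\label{sec:proofs}

\subsection{Decomposition of elliptic elements}\label{sec:cut}

Let $Y$ be a finite subtree of $T$ which contains $o$ and all $so$ for $s\in\Sig$. Put
\[
U=\{u\in G\mid uY\cap Y\neq\emptyset\}.
\]
This is a finite union of cosets of vertex stabilizers, so $\om(U)\leq\om_V$.

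\begin{lemma}\label{lem:cut}
Let $1=g_0,g_1,\dots,g_n=g$ be the prefixes of a geodesic word, and let $e_1,\dots,e_r$ be the edges of $[o,go]$ in their order. There are indices $0=i_0\leq i_1\leq\dots\leq i_{r+1}=n$ such that $e_j\subseteq g_{i_j}Y$ for $1\leq j\leq r$ and $g_{i_j}^{-1}g_{i_{j+1}}\in U$ for $0\leq j\leq r$.
\end{lemma}

\begin{proof}
As $g_{i+1}o\in g_iY\cap g_{i+1}Y$, each union $T_i=g_0Y\cup\dots\cup g_iY$ is a subtree, and $T_n$ contains $[o,go]$. For $1\leq j\leq r$ let $i_j$ be least with $e_j\subseteq g_{i_j}Y$. The tree $T_{i_j}$ contains $o$ and $e_j$, hence also $e_{j-1}$. Thus, $i_{j-1}\leq i_j$. For $0\leq j\leq r$, both $g_{i_j}Y$ and $g_{i_{j+1}}Y$ contain the vertex of $[o,go]$ at distance $j$ from $o$.
\end{proof}

A geodesic word for an elliptic element crosses the same edges twice, up to translation. We cut it at the innermost place where both crossings are fast. The part in between then moves slowly through $T$, and the two outer parts almost determine each other.

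\begin{proposition}\label{prop:decomp}
Let $k\geq1$ and $\eps>0$. There are sets $W,Z\subseteq G$ such that $\om(W)\leq\om_V+\eps$, the set $Z$ consists of $1$ and finitely many cosets of stabilizers of segments of length $k$, and every $g\in E$ can be written as
\[
g=pwq^{-1}\qquad\text{with}\qquad |p|+|w|+|q|=|g|,\quad w\in W,\quad q^{-1}p\in Z .
\]
\end{proposition}

\begin{proof}
Let $\beta=\om_V+\eps/2$ and $\sigma=\sum_{u\in U}e^{-\beta|u|}$. Then $1\leq\sigma<\infty$. Choose an integer $\ell\geq1$ with $2k\log\sigma\leq\ell\eps/2$. Let $W$ be the set of those $w$ which are products of at most $2k|w|/\ell+2k+1$ elements of $U$ whose lengths add up to $|w|$. Since $1\in U$, at most $e^{\beta n}\sigma^{2kn/\ell+2k+1}$ elements of $W$ have length $n$. Hence, $\om(W)\leq\om_V+\eps$. Let $Y'$ be the finite tree $\bigcup_{|h|\leq\ell}hY$. Let $Z$ consist of $1$ and all elements which map some segment of length $k$ in $Y'$ into $Y'$. Then $Z$ has the required form.

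Given $g\in E$, apply Lemma~\ref{lem:cut}, where now $r=2m$. Write $j^*=2m+1-j$, so that $ge_j=e_{j^*}$ for $1\leq j\leq m$. For $0\leq j\leq m$ put
\[
p_j=g_{i_j},\qquad w_j=g_{i_j}^{-1}g_{i_{j^*}},\qquad q_j=g^{-1}g_{i_{j^*}} .
\]
Then $g=p_jw_jq_j^{-1}$, and the lengths add up. The element $w_j$ is a product of $2(m-j)+1$ elements of $U$, again with additive lengths. We have $p_0=q_0=1$ and $e_j\subseteq p_jY\cap q_jY$ for $j\geq1$. Moreover,
\begin{equation}\label{eq:time}
|p_j^{-1}p_{j'}|+|q_j^{-1}q_{j'}|=|w_{j'}|-|w_j|\qquad\text{for }j'\leq j .
\end{equation}
Call $j$ \emph{fast} if $k\leq j\leq m$ and $|w_{j-k+1}|-|w_j|\leq\ell$. Let $j$ be the largest fast index, or $j=0$ if there is none. None of the indices $j+k,j+2k,\dots$ is fast, so $|w_j|\geq\ell\lfloor(m-j)/k\rfloor$. This shows $w_j\in W$.

If $j=0$, then $q_j^{-1}p_j=1\in Z$. Otherwise let $\pi=e_{j-k+1}\cup\dots\cup e_j$. By \eqref{eq:time}, the segments $p_j^{-1}\pi$ and $q_j^{-1}\pi$ lie in $Y'$. The element $q_j^{-1}p_j$ maps the first to the second, so it belongs to $Z$.
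\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\noindent{\bf Lower bound.} Clearly, $\om(E)\geq\om_V$. Fix an edge $e$ with endpoints $y_0,y_1$. By non-degeneracy there are $h_i\in G_{y_i}\setminus G_e$. In each coset $pG_e$ which meets $G(n)$ choose one representative $\bar p\in G(n)$. Given $p\in G(n)$, let $py_i$ be the endpoint of $pe$ which is farther from $o$, and put $g=ph_i\bar p^{-1}$.

The element $g$ fixes $py_i$ and maps $pe$ to $ph_ie\neq pe$. So $g$ is elliptic, and $[o,py_i]$ and $[go,py_i]$ end in different edges. Hence, $pe$ is the last edge of the first half of $[o,go]$. Thus, $g$ determines $pe$, then $\bar p$ and $i$, and finally $p=g\bar ph_i^{-1}$. With $c=\max\{|h_0|,|h_1|\}$ we obtain
\begin{equation}\label{eq:lower}
\#E(2n+c)\geq\#G(n)\geq e^{\om n}.
\end{equation}

\topic{Upper bound} Take $W$ and $Z$ from Proposition~\ref{prop:decomp}, and note that $\om(Z)\leq\om_k\leq\om_V$. Let $N(r)$ be the number of pairs $(p,q)$ with $|p|+|q|=r$ and $q^{-1}p\in Z$. Then
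\begin{equation}\label{eq:conv}
\#E(n)\leq\sum_{r=0}^nN(r)\cdot\#W(n-r).
\end{equation}
It follows that $\om(E)\leq\max\{\om_V+\eps,\nu\}$, where $\nu=\limsup_r\frac1r\log N(r)$. A pair is determined by its shorter entry, the position of this entry, and $q^{-1}p\in Z(r)$. Therefore,
\begin{equation}\label{eq:pairs}
N(r)\leq2\,\#G(r/2)\cdot\#Z(r),
\end{equation}
and $\nu\leq\om/2+\om_k$. Now let $\eps\to0$ and $k\to\infty$.

\topic{Proof of \ref{it:exact}} The case $\om_\infty=0$ is done. Let $G$ be word-hyperbolic, and fix a geodesic from $1$ to each $z\in Z$. Consider a pair counted by $N(r)$, with $z=q^{-1}p$, and let $x\in G$ be an approximate center of the triangle $1,p,q$. For a constant $C$, we have $|x|\leq(r-|z|)/2+C$, and $q^{-1}x$ is within distance $C$ of the geodesic to $z$. The pair is determined by $z$, $q^{-1}x$ and $x$. Thus,
\[
N(r)\leq(r+1)\,\#G(C)\sum_{j=0}^r\#Z(j)\cdot\#G\big((r-j)/2+C\big),
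\]
which gives $\nu\leq\max\{\om_V,\om/2\}$.

\topic{Proof of \ref{it:order}} Choose $k$ such that $Z$ is finite and $\eps$ such that $\om_V+\eps<\om/2$. By \eqref{eq:pairs} and Theorem~\ref{thm:pure} we have $N(r)\in O(e^{\om r/2})$. Since $\sum_je^{-\om j/2}\#W(j)$ converges, \eqref{eq:conv} gives $\#E(n)\in O(e^{\om n/2})$. Together with \eqref{eq:lower} and Theorem~\ref{thm:pure}, this proves the assertion.

\topic{Proof of \ref{it:rd}} Let $\xi_i$ be the characteristic function of the sphere of radius $i$. By the Cauchy--Schwarz inequality and rapid decay,
\[
N(r)=\sum_{i+j=r}\ \sum_{z\in Z(r)}(\xi_i*\xi_j)(z)\leq P(r)\sum_{i+j=r}\big(\#Z(r)\,\#G(i)\,\#G(j)\big)^{1/2}.
\]
Hence, $\nu\leq(\om+\om_k)/2$. \qed

\subsection{Abelian vertex groups}

The aim of this section is to prove Theorem~\ref{thm:abelian}. We use a quotient which is injective on the vertex groups and grows more slowly than $G$. Quotients carry the image of $\Sig$ as generating set.

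\begin{lemma}\label{lem:quotient}
Let $G\to Q$ be a surjective homomorphism which is injective on the vertex groups, and let $\om_Q$ be the growth rate of $Q$. Then $\om(E)\leq(\om+\om_Q)/2$.
\end{lemma}

\begin{proof}
Let $g\in E$, and let $y$ be the midpoint of $[o,go]$. By Lemma~\ref{lem:cut}, some prefix $p$ of a geodesic word for $g$ has $y\in pY$. Put $q=g^{-1}p$. Then $g=pq^{-1}$ and $|p|+|q|=|g|$. As $g$ fixes $y$, we have $y\in qY$, so $q^{-1}p\in U$. The map $U\to Q$ has fibers of bounded size. Hence, up to a bounded number of choices, $(p,q)$ is determined by its shorter entry and the image of the other entry in $Q$. This gives $\#E(n)\leq C\sum_{i\leq n/2}\#G(i)\,\#Q(n-i)$, and we have $\om_Q\leq\om$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
For an amalgam, the abelianization $(H\oplus K)/A$ contains $H$ and $K$ and has polynomial growth. So Lemma~\ref{lem:quotient} and \eqref{eq:lower} give $\om(E)=\om/2$.

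Let $G$ be an HNN extension, and let $\chi\colon G\to\Z$ be the exponent sum of $t$. Its kernel is the amalgam of the groups $H_i=t^iHt^{-i}$ along a line. Let $N$ be the commutator subgroup of $\ker\chi$. The group $\ker\chi/N$ is obtained from $\bigoplus_iH_i$ by identifying $A$ in $H_{i+1}$ with $\varphi(A)$ in $H_i$. Every non-zero sum of such relators has at least two non-zero coordinates. Thus, $H$ embeds in $Q=G/N$. By Lemma~\ref{lem:quotient} it suffices to show $\om_Q<\om$, and we may assume $\om_Q>0$.

For $h\in H\setminus\varphi(A)$ and $h'\in H\setminus A$, the commutator $[h,th't^{-1}]$ is non-trivial by Britton's Lemma. So $N$ is non-trivial, and it acts freely on $T$. Its abelianization is therefore the non-zero group of cycles of the graph $N\backslash T$. Choose $f\in N$ with a non-zero cycle, and let $\rho=d(o,fo)$, where $o$ is the vertex $H$. The height $\chi(g)$ of a vertex $gH$ is well-defined on $N\backslash T$. The cycle of $pfp^{-1}$ is non-zero, and it is supported at heights within $\rho$ of $\chi(p)$.

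For each element of $Q(n)$ fix a word of length at most $n$. As $\ker\chi/N$ is abelian, the element only depends on the multiset of pairs (letter, height of the preceding prefix). Hence, at most $\binom{n+J}{n}$ of these words have all prefixes of height in $[-\eta n,\eta n]$, where $J=\#\Sig\,(2\lfloor\eta n\rfloor+1)$. Fix $\eta>0$ so small that this number is at most $e^{\om_Qn/2}$ for large $n$. Then at least $\frac12e^{\om_Qn}$ words remain. Letters change the height by a bounded amount. So, for a constant $\eta'>0$, each remaining word has $m=\lfloor\eta'n\rfloor$ prefixes $p_1,\dots,p_m$, listed in their order, whose heights are pairwise more than $2\rho$ apart.

Let such a word represent $g\in G$, and let $I\subseteq\{1,\dots,m\}$. Inserting $f$ after each $p_i$ with $i\in I$ gives the element
\[
\Big(\prod_{i\in I}p_ifp_i^{-1}\Big)\,g .
\]
Its image in $Q$ determines the word, and then the cycle of the product determines $I$. Take $\#I=j=\lfloor m/\lambda\rfloor$, where $\log\lambda>\om|f|$. We obtain
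\[
\#G(n+j|f|)\geq\tfrac12e^{\om_Qn}\tbinom mj\geq\tfrac12e^{\om_Qn}\lambda^j .
\]
Letting $n\to\infty$ gives $\om\geq\om_Q+\frac{\eta'}\lambda(\log\lambda-\om|f|)>\om_Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

Both examples are permutational wreath products. The group $D=\langle a,b\mid a^2=b^2=1\rangle$ acts freely on $\Z$ by $a(y)=1-y$ and $b(y)=-1-y$. The map $d\mapsto d(0)$ identifies its Cayley graph with the line $\Z$, and $|d(y)|$ differs from $|y|$ by at most $|d|$.

Let $L=L_1\star L_2$ be a group acting transitively on $\Z$, generated by a finite symmetric set $S$. Let $A=\bigoplus_{y\in\Z}\Z/q\Z$, and let $A_0$ be the summand (the \emph{lamp}) at $0$. We take
\[
G=A\rtimes L=(A\rtimes L_1)\star_A(A\rtimes L_2),\qquad \Sig=A_0SA_0 .
\]
An element of $G$ is elliptic if and only if its image in $L$ is. A non-empty word over $S$ with prefixes $1=u_0,\dots,u_n=u$ lifts to words of length $n$ over $\Sig$. These represent exactly the elements over $u$ whose lamp configuration is supported in the \emph{inverted orbit} $\{u_0(0),\dots,u_n(0)\}$.

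\begin{proof}[Proof of \ref{it:ratio}]
Let $L_1$ and $L_2$ be cyclic of order $2s\geq4$, with generators acting as $a$ and $b$, and let $S=L_1\cup L_2$. The inverted orbit of a word of length $n$ is the range of a walk on $\Z$ with steps $0,\pm1$. It is an interval around $0$ with at most $n+1$ points. Hence, $\log(sq)\leq\om\leq\log(2sq)$, where the lower bound comes from alternating words in odd powers of the generators.

For an element of a vertex group the walk ends within distance one of $0$, so the interval has at most $n/2+2$ points. Conversely, $A$ fixes $T$ and $\#A(2n)\geq q^n$. Thus, $\om_V=\om_\infty=\frac12\log q$.

There are at least $s^j$ elements $vxv^{-1}\in L$ given by alternating words of length $2j+1$ in odd powers. They are elliptic, and their inverted orbits have $2j+2$ points. Therefore,
\[
\om(E)\geq\log q+\tfrac12\log s\geq\om/2+\om_\infty-\tfrac12\log2 .
\]
Now let $s,q\to\infty$ with $\log q/\log(sq)\to2\theta$, and use the upper bound of Theorem~\ref{thm:main}.
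\end{proof}

For \ref{it:dense} we take $L=\langle a,b,c\mid a^2=b^2=c^2=1\rangle$ with $L_1=\langle a,c\rangle$, $L_2=\langle b\rangle$ and $S=\{a,b,c\}$. Straight words $abab\cdots$ light a new lamp at each step, and half of them are elliptic. We choose the action of $c$ such that every departure from a straight word loses more lamps than it gains choices.

\begin{lemma}\label{lem:mix}
There are $M_0$ and an involution $c$ of $\Z$ with $|c(y)|\leq2|y|$ for all $y$ such that the following holds for every power of two $M\geq M_0$. Let $f=cd_1c\cdots d_{m-1}c$ with $1\leq m\leq M^{1/10}$, $d_i\in D\setminus\{1\}$ and $|d_i|\leq M/(100m)$. Let each of $I$ and $J$ be one of the integer intervals $[M,2M)$ and $(-2M,-M]$. Then $\#(f(I)\cap J)\geq\sqrt M/6$.
\end{lemma}

\begin{proof}
Let $M_0$ be a large power of two, and let $c$ fix all $y$ with $|y|<M_0$. We define $c$ separately on each set $\Omega=\{y\mid M\leq|y|<2M\}$. Choose it uniformly among the perfect matchings of $\Omega$, and expose its pairs only when they are needed.

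Fix $f,I,J$, and perform $\tau=\lceil\sqrt M\rceil$ trials. A trial starts at an unexposed point of $I$ and applies the factors of $f$ from right to left. It is aborted if $c$ has to be applied to a point which is exposed or lies outside $\Omega$. It succeeds if it is not aborted and ends in $J$.

In total, at most $2\tau m\leq4M^{3/5}$ points are exposed. So each new value $x$ of $c$ is uniformly distributed on at least $M$ points of $\Omega$. The next point $d_i(x)$ differs from $x$. It lies outside $\Omega$ for at most $4|d_i|$ values of $x$, and it is exposed for at most $2\tau m$ values. Hence, a trial is aborted with probability at most $0.04+4M^{-3/10}$. If it is not, its last value lies in $J$ with probability at least $1/2-2M^{-2/5}$. Thus, given all earlier trials, it succeeds with probability at least $1/3$.

By Hoeffding's inequality, the probability of fewer than $\tau/6$ successes is at most $e^{-\tau/18}$. There are at most $4\mu M^\mu$ triples $(f,I,J)$, where $\mu=M^{1/10}$. For large $M$ we have $4\mu M^\mu e^{-\tau/18}<1$, so some matching works for all triples.
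\end{proof}

Fix this action of $c$, and note that $c(0)=0$. Write $u\in L$ as a reduced word $d_0cd_1\cdots cd_m$ with $d_i\in D$, where $d_0$ and $d_m$ may be empty. We call the $d_i$ the \emph{runs} of $u$ and put $m(u)=m$. Let $R(u)$ be the inverted orbit of this word, and define the \emph{defect}
\[
\Delta(u)=|u|+1-\#R(u).
\]
It counts the prefixes which map $0$ to the same point as some shorter prefix. Hence, the defect of a word is at least the sum of the defects of any non-overlapping factors. In particular, $\Delta(u)\geq m(u)$.

\begin{lemma}\label{lem:defect}
There is a constant $C$ such that, for every $u\in L$ with a longest run $d_{i_0}$,
\[
\sum_{i\neq i_0}\log_2(|d_i|+1)\leq C\Delta(u).
\]
\end{lemma}

\begin{proof}
First, let $v$ be a reduced word with at least two runs. Put $\Delta=\Delta(v)\geq1$ and $M_1=\max\{M_0,(6\Delta)^{10}\}$. Suppose that two runs $d,d'$ have length at least $k\geq4M_1$, and let $dfd'$ be the factor which they span. Let $f$ contain $m\leq\Delta$ letters $c$. We claim that some run inside $f$ is longer than $k/(400\Delta)$.

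If not, Lemma~\ref{lem:mix} applies to $f$ and the power of two $M$ with $k/4<M\leq k/2$. For suitable intervals $I$ and $J$ as in that lemma, the prefixes of $d$ map $0$ to all points of $d(J)$, and the prefixes extending $df$ map $0$ to all points of $df(I)$. This gives $\Delta\geq\#(f(I)\cap J)\geq\sqrt M/6>\Delta$, a contradiction.

The run provided by the claim, together with $d$ or $d'$, gives two runs of length at least $k/(400\Delta)$ with at most $m/2$ letters $c$ between them. There is always at least one $c$ between two runs, so this step can be performed at most $\log_2\Delta$ times in succession. Hence, $k<4M_1(400\Delta)^{\log_2\Delta}$. We conclude that, for some constant $\gamma>0$, every reduced word with two runs of length at least $2^r$ has defect at least $2^{\gamma\sqrt r-1}$.

Now let $n_r$ be the number of runs $d_i$ of $u$ with $i\neq i_0$ and $|d_i|\geq2^r$. If $n_r>0$, then $u$ has $n_r+1$ runs of length at least $2^r$. Grouping consecutive ones into pairs, we get at least $n_r/2$ non-overlapping factors to which the above applies. So $n_r\leq4\Delta(u)2^{-\gamma\sqrt r}$. The sum in the lemma is at most $\sum_{r\geq0}n_r$, and $\sum_r2^{-\gamma\sqrt r}$ converges.
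\end{proof}

\begin{proof}[Proof of \ref{it:dense}]
Let $q\geq\max\{216,\,24\cdot4^C\}$. By Lemma~\ref{lem:defect} and $\Delta(u)\geq m(u)$,
\[
q^{-\Delta(u)}\leq24^{-m(u)}\prod_{i\neq i_0}(|d_i|+1)^{-2}.
\]
Given $|u|$, $m$, $i_0$ and the other runs, there are at most two choices for $d_{i_0}$. Since $\sum_{d\in D}(|d|+1)^{-2}<3$, we obtain for every $j$:
\begin{equation}\label{eq:kraft}
\sum_{|u|=j}4^{m(u)}q^{-\Delta(u)}\leq\sum_{m\geq0}2(m+1)2^{-m}=8 .
\end{equation}

Next, we account for non-reduced words. A word of length at most $n$ over $\Sig$ defines a walk from $1$ to some $u$ in the Cayley tree of $L$. It visits a subtree $\mathcal T$ consisting of $[1,u]$ and $\ell$ further vertices, where $|u|+2\ell\leq n$. Its lamps lie in $\mathcal T(0)=\{v(0)\mid v\in\mathcal T\}$, a set of size at most $\#R(u)+\ell$.

For a vertex $p$ of $[1,u]$, the \emph{branch} at $p$ is the set of further vertices whose nearest point on $[1,u]$ is $p$. Let $\ell_p$ be its size. Its vertices have the form $pv$ with $|v|\leq\ell_p$. Hence, $|v(0)|\leq2^{\ell_p}$, and $v(0)=d(0)$ for some $d\in D$ with $|d|\leq2^{\ell_p}$. If $p$ has distance at least $2^{\ell_p}$ from both ends of its run, then $pd\in[1,u]$ and $pv(0)\in R(u)$. We delete all such branches; this does not change $\mathcal T(0)$.

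For given $u$, the pruned tree is described by $2(m(u)+1)$ lists of branches, one for each end of a run. A branch of size $i\geq1$ in a given list has at most $2^i$ possible positions. It has at most $9^i$ shapes, since it is traced by a walk of length $2i$. As $\sum_{i\geq1}18^i\,54^{-i}=1/2$, summing over all pruned trees gives
\[
\sum_{\mathcal T}54^{-\ell(\mathcal T)}\leq\Big(\sum_{k\geq0}2^{-k}\Big)^{2(m(u)+1)}=4^{m(u)+1}.
\]
Therefore, the number of elements of $G(n)$ over $u$ is at most
\[
q^{|u|+1-\Delta(u)}\;4^{m(u)+1}\;(54q)^{(n-|u|)/2}.
\]
By \eqref{eq:kraft} and $\sqrt{54q}\leq q/2$ it follows that
\[
\#G(n)\leq32\sum_{j=0}^nq^{j+1}(q/2)^{n-j}\leq64\,q^{n+1}.
\]

On the other hand, for $n\geq1$ let $j\in\{n-1,n\}$ be odd. The word $aba\cdots a$ of length $j$ is conjugate to $a$ or $b$, and its inverted orbit has $j+1$ points. Thus, $\#E(n)\geq q^n$. This shows $\om=\log q$ and $\#E(n)/\#G(n)\geq1/(64q)$.

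Finally, let $u\in L_1\cup L_2$. Every second letter of $u$ is $c$, or else $|u|\leq1$; so $\#R(u)\leq|u|/2+2$. A word of length at most $n$ for an element of a vertex group therefore reaches at most $n/2+2$ lamps. There are at most $3^{n+1}$ walks of length at most $n$. Hence, $\om_V\leq\frac12\log q+\log3$, which is at most $(1/2+\eps)\om$ for large $q$.
\end{proof}

\end{document}
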